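\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Locate}{\textsc{Locate}}

\title{Solving Markov Decision Processes with Nearly Square-Root\\ Horizon Dependence by Eulerian Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that computes an $\eps$-optimal policy of any $\gamma$-discounted Markov decision process of size $m$ in expected time $\tO(m(1-\gamma)^{-1/2-c}\log(1/\eps))$, for every constant $c>0$. Value iteration takes time $\tO(m(1-\gamma)^{-1}\log(1/\eps))$. To our knowledge, every earlier high-accuracy bound for general instances was at least linear in the horizon $(1-\gamma)^{-1}$ or at least quadratic in the number of states. The result extends to total-reward problems in which every policy terminates in bounded expected time.

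The algorithm follows a path of regularized problems in about $(1-\gamma)^{-1/2}$ long steps. Convexity shows that these steps make small errors on average over the states, although individual errors can be large. We repair the errors in time roughly proportional to their $\ell_1$ norm. The tool is a data structure that locates the large entries of the solution to a directed Laplacian system and can be updated when the policy changes. It is built from Eulerian sparsifiers and analyzed by potential theory on the cone of nonnegative vectors.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Spectral algorithms for directed graphs were developed largely in order to compute with Markov chains. Eulerian sparsifiers \cite{CKPPRSV17} lead to nearly-linear time solvers for directed Laplacian systems \cite{CKPPSV16,CKKPPRS18,PS22}. Jambulapati, Sachdeva, Sidford, Tian, and Zhao \cite{JSSTZ24} substantially reduced the overheads of both primitives, and sparsifiers of optimal size are now known to exist \cite{PSZZ26}. As a result, one can evaluate a \emph{fixed} Markov chain with running time only polylogarithmic in its time horizon. In this paper we show that these tools also speed up \emph{optimization} over Markov chains.

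\begin{definition}[MDP]\label{def:mdp}
A Markov decision process has states $\cS$ and actions $\cA=\bigsqcup_{u\in\cS}\cA_u$, with each $\cA_u$ nonempty. Action $a$ has a reward $r_a\in[-1,1]$ and a transition vector $p_a\in\mathbb{R}^{\cS}_{\ge0}$ with $\|p_a\|_1\le1$; the process terminates with the remaining probability. The \emph{size} is $m=|\cA|+\sum_a\nnz(p_a)$. The MDP has \emph{horizon} $H$ if every policy, from every state, terminates within $H$ steps in expectation. The optimal total reward $v^*$ is the fixed point of
\[(\cT v)_u=\max_{a\in\cA_u}\{r_a+p_a^\top v\}.\]
A policy is \emph{$\eps$-optimal} if its expected total reward is at least $v^*_u-\eps$ from every state $u$.
\end{definition}

A $\gamma$-discounted MDP is the case $\|p_a\|_1=\gamma$, and it has horizon $H=(1-\gamma)^{-1}$.

High-accuracy algorithms for MDPs fall into two families. The first is based on dynamic programming. Value iteration needs about $H$ passes over the input. The known bounds for policy iteration are also at least $H$ rounds (see \cite{Put94,Ye11}), so evaluating each policy with a fast solver gives no improvement. Variance reduction \cite{SWWY18,JKSW24} helps on dense instances, at the price of a higher power of $H$. Moreover, a natural class of first-order methods provably needs $\Omega(H)$ iterations \cite{GG23}.

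The second family treats the MDP as a linear program. Interior point methods depend only polylogarithmically on $H$ \cite{CLS19,BLLSSSW21}. However, their Newton systems are not Laplacian, and their running times are at least $|\cS|^2$ even when $m=O(|\cS|)$. On large sparse instances of moderate horizon, the best bound has therefore remained that of value iteration.

\subsection{Our results}

We reduce the dependence on the horizon almost quadratically, and keep the dependence on the size nearly linear.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an MDP of size $m$, a bound $H\ge2$ on its horizon, $\eps\in(0,\frac12)$, and an integer $L\ge1$, returns an $\eps$-optimal deterministic policy and a vector $v$ with $\|v-v^*\|_\infty\le\eps$. Its expected running time is
\[m\cdot H^{\frac12+\frac1L}\cdot\log^{O(L)}(2mH)\cdot\log\frac1\eps .\]
\end{theorem}

For constant $L$ the overhead is polylogarithmic, and for slowly growing $L$ the bound is $(m\sqrt H)^{1+o(1)}\log\frac1\eps$. For example, a sparse MDP with $n$ states and horizon $n$ is solved in time $n^{1.5+o(1)}$, where the earlier bounds in Table~\ref{tab:sota} are at least $n^2$. As in \cite{JSSTZ24}, running times count arithmetic operations; we do not analyze bit complexity.

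\begin{table}[ht]
\centering
\begin{tabular}{ccc}
\toprule
Method & Runtime & Approach\\
\midrule
classical, see \cite{Put94} & $mH$ & value iteration\\
\cite{Put94} with \cite{CKKPPRS18} & $mH$ & policy iteration\\
\cite{SWWY18} & $m+|\cA|H^3$ & variance reduction\\
\cite{JKSW24} & $m+|\cA|H^2$ & variance reduction\\
\cite{BLLSSSW21} & $|\cS||\cA|+|\cS|^{2.5}$ & interior point\\
\midrule
Theorem~\ref{thm:main} & $mH^{1/2+c}$ & local path following\\
\bottomrule
\end{tabular}
\caption{\textbf{High-accuracy algorithms for discounted MDPs.} Factors polylogarithmic in $mH/\eps$ are omitted, and $c>0$ is an arbitrarily small constant.}
\label{tab:sota}
\end{table}

The main intermediate result is a warm-start theorem (Theorem~\ref{thm:warm}). Given a subsolution $x_0$ of a regularized Bellman equation with $n$ states and solution $x^*$, it approximates $x^*$ in time roughly $n+\|x^*-x_0\|_1$. We leave open whether MDPs can be solved in nearly-linear time with polylogarithmic dependence on $H$. Our argument uses convexity, so it does not apply to stochastic games.

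\subsection{Overview of approach}

We add a strongly convex penalty on the policy with weight $\tau$, and decrease $\tau$ to zero. The optimal value of each state is a convex function of $\tau$ with slope $\tO(H)$. While $\tau$ is halved in $\sqrt H$ equal steps, linear extrapolation of such a function has \emph{average} error $\tO(\tau)$, which is the scale on which Newton's method works. In any one step, however, some states may have error $\tau\sqrt H$, and repairing them can take $\sqrt H$ sequential Newton steps. We make these steps cheap by running each one only on the states that move. Most of the paper is about finding those states.

\subsection{Related work}

\paragraph{Regularized MDPs.} That policy iteration is Newton's method is classical \cite{PB79}, and regularized Bellman operators are studied in \cite{GSP19}. The use of convexity to get a cooling schedule of square-root length comes from the annealing algorithm of \v{S}tefankovi\v{c}, Vempala, and Vigoda \cite{SVV09}. Their schedule adapts to one convex function, whereas we have one function per state. Our reduction to coin flips follows \cite{ZP96}, with an added majority gadget.

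\paragraph{Directed Laplacian solvers.} We use the sparsified squaring chain of \cite{CKPPRSV17} together with the two-sided factorization of Peng and Spielman \cite{PS14}. Scaling a chain by its occupancy measure to make it diagonally dominant in both rows and columns is from \cite{CKPPSV16,AJSS19}.

\paragraph{Local and dynamic solvers.} Pushing a nonnegative residual goes back to \cite{ACL06}. Recent work speeds this up on undirected graphs by solving systems on growing active sets \cite{WY26,LXYZ26}, and \cite{FGY25} predicts active sets for symmetric systems by preprocessing. The term \emph{locator} is from dynamic electrical flows \cite{GLP21}. We need a locator for directed chains that change, with an $\ell_\infty$ guarantee and adaptive queries. Sweeping, capacity, energy, and overlapping domain decomposition are classical, and we prove the forms of them that we need.

\subsection{Roadmap}

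Section~\ref{sec:prelims} fixes notation and Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:static} constructs locators and Section~\ref{sec:update} updates them. Section~\ref{sec:warm} proves the warm-start theorem, and Section~\ref{sec:path} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{General notation.} Inequalities and maxima of vectors and matrices are entrywise. We write $\{x\ge t\}$ for $\{v:x_v\ge t\}$, write $x_S$ for $x$ zeroed outside $S$, and let $\|x\|_M^2=x^\top Mx$, also for asymmetric $M$. We fix a large parameter $N$, eventually $(mH)^{O(1)}$. All dimensions are at most $N$, and all vectors passed to subroutines have entries bounded by $N^{O(1)}$. The notation $\tO$ hides a fixed power of $\log N$. A quantity is \emph{negligible} if it can be made at most $N^{-c}$ for any desired constant $c$. Every randomized subroutine fails with negligible probability and is called $N^{O(1)}$ times, so we condition on the success of all of them.

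\paragraph{Chains.} Fix $\kappa\le N$. A \emph{chain} on a set $V$ of $n$ states is a row-substochastic matrix $P$ with $O(1)$ nonzeros per row and column, such that $G=(I-P)^{-1}$ satisfies $G\one\le\kappa\one$. Let $h_C(u)$ be the probability that the walk from $u$ visits $C\subseteq V$, counting time zero. If $f\ge0$, $f\ge Pf$, and $f\ge1$ on $C$, then $f\ge h_C$. For $\rho\ge0$ supported on $C$, the strong Markov property gives the \emph{maximum principle}
\begin{equation}\label{eq:max}
G\rho\le\Big(\max_{v\in C}(G\rho)_v\Big)h_C .
\end{equation}

\paragraph{Sparsifiers and solvers.} An \emph{Eulerian Laplacian} is a matrix with nonpositive off-diagonal entries and zero row and column sums. We write $B\approx_\epsilon A$ if $|x^\top(B-A)z|\le\epsilon\|x\|_A\|z\|_A$ for all $x,z$.

\begin{proposition}[\cite{JSSTZ24}, Theorem 2]\label{prop:sparsify}
Given $\epsilon\in(0,1)$ and an $n\times n$ Eulerian Laplacian $A$ whose edge weights are integers at most $N^{O(1)}$, one can compute in time $\tO(\nnz(A))$ an Eulerian Laplacian $B\approx_\epsilon A$ with $\tO(n\epsilon^{-2})$ nonzeros.
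\end{proposition}

\begin{proposition}[\cite{CKPPSV16,CKKPPRS18}; see \cite{JSSTZ24}, Section 8]\label{prop:solve}
For a chain $P$ on $n$ states, a linear system in $I-P$ or $I-P^\top$ can be solved with negligible error and residual in time $\tO(n)$.
\end{proposition}

A principal submatrix $P_{SS}$ is again a chain, so systems restricted to $S$ take time $\tO(|S|)$.

\paragraph{Kernels and sweeping.} Call $A$ \emph{balanced} if it is invertible, has nonpositive off-diagonal entries, and has nonnegative row and column sums. Then $x^\top Ax\ge0$ for all $x$, and $M=A^{-1}\ge0$. We call $M$ a \emph{kernel} if in addition its entries are at most $1$. For any inverse $M=A^{-1}$, let $M^S$ be $(A_{SS})^{-1}$ padded with zeros. If $M$ is a kernel, then so are $M^\top$ and (on the index set $S$) $M^S\le M$. As in \eqref{eq:max}, for $r\ge0$ the \emph{potential} $Mr$ attains its maximum on the support of $r$.

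The \emph{sweep} of $r\ge0$ out of $S$ is $r^S=r-AM^Sr$. It is nonnegative, linear in $r$, and zero on $S$. It satisfies $\|r^S\|_1\le\|r\|_1$, and $(r^S)^{S'}=r^{S'}$ for $S\subseteq S'$. Since $Mr^S=Mr-M^Sr$,
\begin{equation}\label{eq:sweep}
Mr^S\le Mr\text{ with equality outside }S,\qquad \|Mr^S\|_\infty=\max_{v\notin S}(Mr)_v .
\end{equation}

The next two lemmas use nonnegativity as a substitute for symmetry.

\begin{lemma}\label{lem:cone}
For a kernel $M$ and $a,b\ge0$, we have $a^\top Mb\le2\|a\|_M\|b\|_M$.
\end{lemma}
\begin{proof}
Write $Mb-Ma=d_+-d_-$ with $d_\pm\ge0$ of disjoint supports. Then $d_+^\top(b-a)=d_+^\top Ad_+-d_+^\top Ad_-\ge0$. Since $Mb\le Ma+d_+$ and $d_+\le Mb$,
\[a^\top Mb\le a^\top Ma+a^\top d_+\le a^\top Ma+b^\top d_+\le\|a\|_M^2+\|b\|_M^2 .\]
Replace $(a,b)$ by $(ta,b/t)$ and optimize over $t>0$.
\end{proof}

\begin{lemma}[Peeling]\label{lem:peel}
Let $M$ be a kernel, $r\ge0$, and $\tau\ge N^{-O(1)}$. For some $\Lambda=O(\log N)$, we can write $r=a+b$ with $a,b\ge0$ and $\|Ma\|_\infty\le\Lambda\tau$, where either $b=0$ or $\|b\|_M^2>\tau\|b\|_1$. In particular,
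\begin{equation}\label{eq:transpose}
\|M^\top r\|_\infty\le\tau\quad\Longrightarrow\quad\|Mr\|_\infty\le\Lambda\tau .
\end{equation}
\end{lemma}
\begin{proof}
Start with $b=r$. While $b^\top Mb\le\tau\|b\|_1$, Markov's inequality shows that $X=\{Mb\le2\tau\}$ carries at least half the mass of $b$. The potential of $b_X$ is at most $2\tau$ on $X$, and hence everywhere. Move $b_X$ from $b$ to $a$. After $O(\log N)$ such rounds $\|b\|_1\le\tau$, so $Mb\le\tau\one$ and we move all of $b$. Under the hypothesis of \eqref{eq:transpose}, every $0\le b\le r$ has $\|b\|_M^2=b^\top M^\top b\le\tau\|b\|_1$, so the process ends with $b=0$.
\end{proof}

\paragraph{Occupancy and capacity.} For a chain $P$ define
\[y=G^\top\one,\qquad Y=\diag(y),\qquad K=GY^{-1},\qquad\check P=Y^{-1}P^\top Y .\]
We have $1\le y_v\le n\kappa$, and $\|G\rho\|_1=y^\top\rho$ for $\rho\ge0$. The matrix $K^{-1}=Y(I-P)=(I-\check P^\top)Y$ has nonnegative row sums and unit column sums, so $K$ is a kernel. For $K^\top$, the sweep $r^S$ is the law of the $P$-walk started from $r$ and stopped when it is first outside $S$. For $K$, the same holds with the reversed walk $\check P$. Let $\check h_C$ denote hitting probabilities for $\check P$.

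The \emph{capacity} of $C$ is $\cp(C)=\|h_C\|_1$. It is subadditive and at least $|C|$. Start one $P$-walk from every state. Let $y^C=(G^{V\setminus C})^\top\one$ count the visits made before hitting $C$, and let $\nu_C$ count the first entrances to $C$. Then
\begin{equation}\label{eq:entrance}
\nu_C=(\one+P^\top y^C)_C,\qquad\|\nu_C\|_1=\cp(C),\qquad y=y^C+G^\top\nu_C .
\end{equation}
Thus $K^\top\nu_C=\one-Y^{-1}y^C$. This function is $1$ on $C$ and $\check P$-harmonic elsewhere, so it equals $\check h_C$.

\begin{lemma}\label{lem:cap}
Let $M\in\{K,K^\top\}$ and $r\ge0$. If $Mr\ge1$ on $C$, then $\cp(C)\le\|r\|_1$. If $r$ is supported on $C$, then $\|r\|_1\le\cp(C)\|Mr\|_\infty$.
\end{lemma}
\begin{proof}
Take $\nu=\nu_C$ if $M=K$, and $\nu=K^{-1}h_C$ if $M=K^\top$. In both cases $\nu\ge0$ is supported on $C$ and has mass $\cp(C)$, and $M^\top\nu\le\one$ with equality on $C$. Both claims follow from $\nu^\top(Mr)=(M^\top\nu)^\top r$.
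\end{proof}

\section{Technical overview}\label{sec:overview}

A Newton step changes the value vector by $G\rho=K(Y\rho)$, where $\rho\ge0$ is the Bellman residual. The $\ell_1$ norm of this change is the mass of $Y\rho$. The following primitive therefore finds the states that move at a cost proportional to their movement.

\begin{definition}[Locator]\label{def:locator}
Let $\Gamma\ge1$ and $\delta\le0.1$. A \emph{$(\Gamma,\delta)$-locator} for a chain $P$ stores a vector $\tilde y$ with $|\log(\tilde y_v/y_v)|\le\delta$ for all $v$. For $M\in\{K,K^\top\}$ and $r\ge0$, the query $\Locate(M,r)$ takes time $\Gamma(1+\nnz(r)+\|r\|_1)$ and returns a set $S$ with
\[\{Mr\ge1\}\subseteq S\subseteq\{Mr\ge\tfrac14\}.\]
\end{definition}

By Lemma~\ref{lem:cap}, the output always satisfies
\begin{equation}\label{eq:size}
|S|\le\cp(S)\le4\|r\|_1 .
\end{equation}

\paragraph{Building a locator.} Eulerian sparsifiers give a nonnegative approximation of the kernel that can be sampled with short walks. It is accurate only in energy, so it can miss states of high potential. We alternate sampling with sweeping. By peeling, each round splits the residual into a part of low potential and a part whose energy has dropped by a constant factor.

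\paragraph{Updating a locator.} Changing the chain on a set $C$ matters only to states that are likely to hit $C$ forwards or backwards in time. There are $\tO(\cp(C))$ of them. We build a fresh locator on a padded neighborhood of these states and combine it with the old one, which multiplies $\Gamma$ by $\tO(1)$.

\paragraph{Repairing a warm start.} We feed in the residual in small steps. If the values on $C$ rise by $\beta$, then all values rise by at least $\beta h_C$, so the $\ell_1$ progress pays for an update on $C$. Arranging the steps in a tree of depth $L$ limits both the accumulated error and the number of nested updates.

\section{Constructing locators}\label{sec:static}

In this section we prove the following, where $\delta_0=1/(20\log N)$.

\begin{proposition}\label{prop:static}
An $(\tO(1),\delta_0)$-locator for a chain on $n$ states can be built in time $\tO(n)$.
\end{proposition}

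We first record two uses of the solver.

\begin{lemma}\label{lem:prune}
Suppose we have $\tilde y$ as in Definition~\ref{def:locator}. Given $M\in\{K,K^\top\}$, $r\ge0$, and $S$, each of the following takes time $\tO(|S|+\nnz(r))$.
\begin{enumerate}
\item Compute $\tilde r\ge r^S$ with $\|\tilde r\|_1\le2\|r\|_1+1$ and $\nnz(\tilde r)\le\nnz(r)+O(|S|)$. For $M=K^\top$ this does not use $\tilde y$.
\item If $S\supseteq\{Mr\ge\frac14\}$, compute a valid answer to $\Locate(M,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside $S$, the sweep equals $r+P^\top(G^S)^\top r$ for $K^\top$, and $r+YPG^SY^{-1}r$ for $K$. Evaluate these by Proposition~\ref{prop:solve} and round up. In the second case, using $\tilde y$ for $y$ changes each term by a factor within $\exp(\pm0.2)$, so we multiply by $\exp(0.2)$. For the second item, \eqref{eq:sweep} gives $0\le Mr-M^Sr\le\frac14\one$. Estimate $M^Sr$ up to a factor $\exp(\pm0.1)$ and negligible additive error, and keep the states whose estimate is at least $\frac12$.
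\end{proof}

\subsection{A nonnegative approximate inverse}

We need a form of sparsified squaring \cite{CKPPRSV17}, proved in Appendix~\ref{app:square}.

\begin{lemma}\label{lem:square}
Let $A$ be an $n\times n$ balanced matrix with row and column sums at least $\alpha\in[\frac12,1]$ and diagonal at most $1/t$, where $N^{-O(1)}\le t\le\frac12$. Let $1/N\le\epsilon<1$. In time $\tO(\nnz(A)\epsilon^{-2})$ we can compute a balanced $A^+\approx_\epsilon A(I-\frac t2A)$ with $\tO(n\epsilon^{-2})$ nonzeros and with row and column sums at least $\alpha-\frac t2$.
\end{lemma}

\begin{lemma}\label{lem:Z}
Let $A$ be an $n\times n$ balanced matrix with $O(n)$ nonzeros of size $N^{O(1)}$, whose row and column sums are at least $1$. Let $M=A^{-1}$. In time $\tO(n)$ we can build an implicit matrix $Z\ge0$ such that
\begin{equation}\label{eq:Z}
|a^\top(M-Z)b|\le\tfrac14\|a\|_M\|b\|_M\qquad\text{for all }a,b\ge0 .
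\end{equation}
Given $r\ge0$ and $\tau>0$, we can then list a superset of $\{Zr\ge\tau\}$ of size $\tO(1+\|r\|_1/\tau)$, in time $\tO(1+\nnz(r)+\|r\|_1/\tau)$. The same holds for $Z^\top$.
\end{lemma}
\begin{proof}
Let $t_0=1/(2\max_vA_{vv})$ and $t_j=1.5^jt_0$. Let $J=O(\log N)$ be the first index with $t_J\ge\frac13$, so that $t_J\le\frac12$. Put $\epsilon=1/(200(J+1))$ and $A_0=A$. For $j<J$ let
\[W_j=I-\tfrac{t_j}2A_j,\qquad\hat A_j=A_jW_j,\qquad A_{j+1}\approx_\epsilon\hat A_j\ \text{ by Lemma~\ref{lem:square}}.\]
The hypotheses of that lemma hold inductively. The row and column sums of $A_j$ are at least $1-\sum_{i<j}t_i/2\ge\frac12$. The diagonal of $\hat A_j=\frac1{2t_j}(I-(I-t_jA_j)^2)$ is at most $\frac1{2t_j}$, so that of $A_{j+1}$ is at most $\frac{1+\epsilon}{2t_j}\le\frac1{t_{j+1}}$. In particular, $W_j$ is the average of $I$ and a nonnegative matrix with row and column sums below $1$, so its symmetric part is positive definite.

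Write $M_j=A_j^{-1}$, $\hat M_j=\hat A_j^{-1}$, and $\|\cdot\|_j=\|\cdot\|_{M_j}$. Direct calculation gives
\begin{equation}\label{eq:ident}
\hat M_j=M_j+\tfrac{t_j}2W_j^{-1},\qquad\hat M_jW_j=M_j,\qquad M_j=\tfrac{t_j}2I+W_j\hat M_jW_j .
\end{equation}

\emph{One level.} Put $\epsilon'=\epsilon/\sqrt{1-\epsilon}$. For all real $a,b$,
\[|a^\top(M_{j+1}-\hat M_j)b|=|(\hat M_j^\top a)^\top(\hat A_j-A_{j+1})(M_{j+1}b)|\le\epsilon'\|a\|_{\hat M_j}\|b\|_{j+1}.\]
Taking $b=a$ shows $\|a\|_{\hat M_j}\le(1+\epsilon')\|a\|_{j+1}$. The first identity in \eqref{eq:ident} shows $\|a\|_j\le\|a\|_{\hat M_j}$. Hence
\begin{equation}\label{eq:level}
|a^\top(M_{j+1}-\hat M_j)b|\le2\epsilon\|a\|_{j+1}\|b\|_{j+1},\qquad\|a\|_i\le1.1\|a\|_j\ \text{ for }i\le j .
\end{equation}

\emph{Energies stay bounded.} Let $b_0=b\ge0$ and $b_{j+1}=W_jb_j\ge0$. By \eqref{eq:ident}, $M_jb_j=M_0b+\sum_{i=1}^j(M_i-\hat M_{i-1})b_i$. Multiply by $b_j^\top$, and apply Lemma~\ref{lem:cone} and \eqref{eq:level}:
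\[\|b_j\|_j^2\le2\|b_j\|_0\|b\|_0+2\epsilon\sum_{i=1}^j\|b_j\|_i\|b_i\|_i\le2.2\|b_j\|_j\Big(\|b\|_0+\epsilon J\max_i\|b_i\|_i\Big).\]
It follows that $\max_j\|b_j\|_j\le3\|b\|_M$. The transposed argument gives the same bound for $a_0=a\ge0$ and $a_{j+1}=W_j^\top a_j$.

\emph{The operator.} Let $Z_J=M_J$ and $Z_j=\frac{t_j}2I+W_jZ_{j+1}W_j$. By \eqref{eq:ident} and \eqref{eq:level},
\[|a^\top(M-Z_0)b|\le\sum_{j<J}|a_{j+1}^\top(\hat M_j-M_{j+1})b_{j+1}|\le18\epsilon J\|a\|_M\|b\|_M\le\tfrac18\|a\|_M\|b\|_M .\]
We have $M_J=t_J\sum_{i\ge0}(I-t_JA_J)^i$, and $I-t_JA_J$ has row and column sums at most $\frac56$. Obtain $Z$ from $Z_0$ by truncating this series after $O(\log N)$ terms. The change is negligible. Since $M\ge0$ and $M_{vv}\ge1/A_{vv}$,
\begin{equation}\label{eq:coercive}
\|a\|_M\ge N^{-O(1)}\|a\|_1\qquad\text{for }a\ge0,
\end{equation}
where $\|a\|_1$ is the $\ell_1$ norm. This proves \eqref{eq:Z}.

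Finally, $Z$ is a sum of $O(\log N)$ terms. Each is a coefficient at most $1$ times a product of $O(\log N)$ explicit nonnegative matrices with row and column sums at most $1$. For each term, run $\lceil O(\log^2N)\|r\|_1/\tau\rceil$ independent killed walks through its factors, started from $r/\|r\|_1$, and list their endpoints. If $(Zr)_v\ge\tau$, then some term contributes $\Omega(\tau/\log N)$ at $v$, so $v$ is missed with negligible probability.
\end{proof}

The bound \eqref{eq:Z} holds for all vectors at once, and each query uses fresh walks. Queries may therefore be chosen adaptively.

\subsection{From energy to pointwise accuracy}

\begin{lemma}\label{lem:superset}
In the setting of Lemma~\ref{lem:Z}, suppose that $A$ is $I-P$ with rows and columns scaled by known factors in $[1,N^{O(1)}]$, where $P$ is a chain. Given $r\ge0$, we can find a superset of $\{Mr\ge1\}$ in time $\tO(1+\nnz(r)+\|r\|_1)$. The same holds for $M^\top$.
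\end{lemma}
\begin{proof}
Take $J=O(\log N)$ sufficiently large and $\tau=1/(4\Lambda J)$. Start with $S_0=\emptyset$. In round $j$, let $r_j=r^{S_j}$ and compute an upper estimate $\tilde r_j$ of it as in Lemma~\ref{lem:prune}. Form $S_{j+1}$ by adding a superset of $\{Z\tilde r_j\ge\tau\}$ to $S_j$. Each round adds $\tO(1+\|r\|_1)$ states, which gives the running time.

We show by induction that $r_j=a_j+b_j$, where $a_j,b_j\ge0$ and
\[\|Ma_j\|_\infty\le2\Lambda\tau j,\qquad\|b_j\|_M\le2^{-j}\|r\|_M .\]
Let $a'$ and $b'$ be the sweeps of $a_j$ and $b_j$ out of $S_{j+1}$. Apply Lemma~\ref{lem:peel} with parameter $2\tau$ to write $b'=a''+b_{j+1}$, and set $a_{j+1}=a'+a''$. The first bound follows from \eqref{eq:sweep}. For the second, suppose $b_{j+1}\ne0$. It is supported outside $S_{j+1}$, where $Zb_j\le Z\tilde r_j<\tau$. Also $Mb_{j+1}\le Mb'\le Mb_j$. By \eqref{eq:Z},
\[\|b_{j+1}\|_M^2\le b_{j+1}^\top Mb_j\le\tau\|b_{j+1}\|_1+\tfrac14\|b_{j+1}\|_M\|b_j\|_M .\]
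Peeling guarantees $\tau\|b_{j+1}\|_1<\frac12\|b_{j+1}\|_M^2$, so $\|b_{j+1}\|_M\le\frac12\|b_j\|_M$.

By \eqref{eq:coercive}, $b_J$ is negligible. Hence $\|Mr_J\|_\infty<1$, and \eqref{eq:sweep} shows that $Mr<1$ outside $S_J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
Compute $\tilde y$ with $\one\le(I-P^\top)\tilde y\le(1+\delta_0)\one$, so that $y\le\tilde y\le(1+\delta_0)y$. The matrix $\tilde A=\diag(\tilde y)(I-P)$ is balanced with column sums at least $1$. By \eqref{eq:transpose}, $\tilde A^{-1}\one\le\Lambda\one$. Compute $z$ with $\one\le\tilde Az\le2\cdot\one$, so that $0\le z\le2\Lambda\one$. Then $A=\tilde A\,\diag(\one+z)$ has row and column sums at least $1$, and $K\le O(\Lambda)A^{-1}$. Lemma~\ref{lem:superset}, applied to $O(\Lambda)r$, finds a superset of $\{Kr\ge\frac14\}$ or of $\{K^\top r\ge\frac14\}$. Finish with Lemma~\ref{lem:prune}.
\end{proof}

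\section{Updating locators}\label{sec:update}

We first use a locator to find the states that are likely to hit a given set.

\begin{lemma}[Hulls]\label{lem:hull}
Given a $(\Gamma,\delta)$-locator, a nonempty set $C$, and $\epsilon\in[\frac1N,1]$, we can find $S\supseteq\{h_C\ge\epsilon\}$ with $\cp(S)=\tO(\cp(C)/\epsilon)$ in time $\tO(\Gamma\cp(C)/\epsilon)$. The same holds for $\check h_C$.
\end{lemma}
\begin{proof}
Use $M=K$ for $h_C$ and $M=K^\top$ for $\check h_C$. Start with $\mu=\frac1n\one_C$, so that $M\mu\le\one$. In each round, double $\mu$ on $C\setminus\Locate(M,\mu)$. The added vector has potential below $1$ on its support, and hence everywhere. Since $M_{vv}\ge1/(n\kappa)$, within $O(\log N)$ rounds every $v\in C$ has been returned at least once. At that point $M\mu\ge\frac14$ on $C$ and $\|M\mu\|_\infty=O(\log N)$. Lemma~\ref{lem:cap} gives $\|\mu\|_1=O(\cp(C)\log N)$. The hitting probability is at most $4M\mu$, so we return $\Locate(M,4\mu/\epsilon)$ and apply \eqref{eq:size}.
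\end{proof}

Vectors and chains are stored in persistent search trees, so creating a new version leaves the old one available.

\begin{proposition}\label{prop:update}
Let $P$ and $P'$ be chains whose rows agree outside a given set $C$. Given a $(\Gamma,\delta)$-locator for $P$ with $\delta+\delta_0\le0.1$, we can build an $(\tO(\Gamma),\delta+\delta_0)$-locator for $P'$ in time $\tO(\Gamma(1+\cp(C)))$. Here capacity refers to $P$. The old locator remains usable.
\end{proposition}
\begin{proof}
Primes denote quantities of $P'$. Assume $C\neq\emptyset$ and let $\epsilon=\delta_0/4$. By Lemma~\ref{lem:hull}, find
\[B\supseteq\{\check h_C\ge\epsilon\}\supseteq C,\qquad U\supseteq\{\phi\ge\tfrac1{16}\},\quad\text{where }\phi=h_B .\]
Both sets have size $\tO(\cp(C))$. Let $D=V\setminus B$. The vectors $\phi$, $y^C$, and $\nu_C$ do not depend on the rows in $C$, so they are the same for $P$ and $P'$. By \eqref{eq:entrance},
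\begin{equation}\label{eq:outside}
y'\ge y^C\ge(1-\epsilon)y\quad\text{on }D .
\end{equation}
It follows that $K'^D\le2K$. Build a locator for $P'_{UU}$ by Proposition~\ref{prop:static}. The occupancy vector of that chain is at most $y'$, so its kernel dominates $K'^U$.

\paragraph{Answering queries.} Let $M\in\{K',K'^\top\}$ and $r\ge0$. By Lemma~\ref{lem:prune}, it suffices to find a superset of $\{Mr\ge\frac14\}$. Take $J=2i+2$ with $i=O(\log N)$ sufficiently large, and $\tau=1/(32\Lambda^2J)$. Start with $S_0=\emptyset$. In round $j$, compute $\tilde r_j\ge r_j=r^{S_j}$ by Lemma~\ref{lem:prune}. Using the new locator on $U$ and the old locator, form $S_{j+1}$ by adding supersets of
\[\{M^U\tilde r_j\ge\tau\}\qquad\text{and}\qquad\{M^D\tilde r_j\ge\tau\}.\]
By \eqref{eq:size}, each round adds $\tO(1+\|r\|_1)$ states, independently of $\Gamma$. The total time is therefore $\tO(\Gamma(1+\nnz(r)+\|r\|_1))$. By \eqref{eq:sweep}, it remains to show $\|Mr_J\|_\infty<\frac14$.

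We first claim the following. Suppose $a\ge0$ is supported on $\{\phi\ge\frac14\}$ and $X=U$, or $a$ is supported on $\{\phi<\frac14\}$ and $X=D$. Then
\begin{equation}\label{eq:deep}
\|M^Xa\|_\infty\le\tau\quad\Longrightarrow\quad\|Ma\|_\infty\le2\Lambda^2\tau .
\end{equation}
Let $\omega=\|K'a\|_\infty$. In the first case, \eqref{eq:max} gives $K'a\le4\omega\phi$, which is at most $\omega/4$ outside $U$. So $K'a\le K'^Ua+\frac\omega4\one$ by \eqref{eq:sweep}. In the second case, the Markov property gives $K'a\le K'^Da+\omega\phi$, and $\omega$ is attained at a state with $\phi<\frac14$. In both cases $\omega\le\frac43\|K'^Xa\|_\infty$. This proves \eqref{eq:deep} for $M=K'$. For $M=K'^\top$, apply \eqref{eq:transpose} before and after this inequality.

Now follow a particle started from the measure $r$. It moves by $P'$ if $M=K'^\top$, and by $\check P'$ if $M=K'$. In round $j$ it walks until it is outside $S_{j+1}$, so its law after that round is $r_{j+1}$. Say that it \emph{retires} in round $j$ if its path in that round, including both endpoints, either
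\begin{itemize}
\item stays in $U$ and ends in $\{\phi\ge\frac14\}$, or
\item stays in $D$ and ends in $\{\phi<\frac14\}$.
\end{itemize}
Let $a$ be the law of the endpoint on one of these two events, and let $X$ be the corresponding set. Then $a$ is dominated by the sweep of $(r_j)_X$ out of $S_{j+1}$ for the kernel $M^X$. Hence $\|M^Xa\|_\infty\le\tau$, by \eqref{eq:sweep} and the choice of $S_{j+1}$. Later sweeps do not increase potentials. By \eqref{eq:deep}, particles that ever retire contribute at most $2J\cdot2\Lambda^2\tau=\frac18$ to $Mr_J$.

A surviving particle that does not retire in a round must, during that round, pass from $\{\phi\le\frac1{16}\}$ to $\{\phi\ge\frac14\}$, or from $\{\phi=1\}$ to $\{\phi<\frac14\}$. If it never retires, one of these passages occurs at least $i+1$ times. So, read in either direction, its path has at least $i$ upcrossings by $\phi$ of $[\frac1{16},\frac14]$ or of $[\frac14,1]$. Along the $P'$-walk, $\phi$ is a nonnegative supermartingale, so $i$ upcrossings of either interval have probability at most $4^{-i}$. The total $P'$-weight of all finite paths with this property, from all starting states, is therefore at most $2n\kappa4^{-i}$. The $\check P'$-weight of a path is at most $n\kappa$ times the $P'$-weight of its reversal. Thus particles that never retire contribute negligible mass to $r_J$, and $\|Mr_J\|_\infty<\frac14$.

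\paragraph{Updating the occupancy estimate.} For $M=K'^\top$, the search for $S_J$ does not use $\tilde y'$, so we may use it to compute $\tilde y'$. On $B\setminus C$ we have $y^C=\one+P^\top y^C$. The boundary values are $0$ on $C$ and, by \eqref{eq:outside}, within a factor $1.2$ of $\tilde y$ on $D$. The solution is a nonnegative combination of the source and the boundary values, so relative errors in the latter are not amplified. One solve on $B\setminus C$ and \eqref{eq:entrance} therefore give $\tilde\nu$ with $\nu_C\le\tilde\nu\le2\nu_C$.

Find $T\supseteq B\cup\{K'^\top\tilde\nu\ge\epsilon\}$ of size $\tO(\cp(C))$. Outside $T$, both $y^C_v/y_v$ and $y^C_v/y'_v$ lie in $[1-\epsilon,1]$. Set $\tilde y'=\tilde y$ there, and solve $\tilde y'=\one+P'^\top\tilde y'$ on $T$. The logarithmic error is at most $\delta-\log(1-\epsilon)$ plus a negligible term, which is at most $\delta+\delta_0$.
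\end{proof}

\section{Solving regularized MDPs from a warm start}\label{sec:warm}

We work with a normal form, to which Section~\ref{sec:path} reduces every MDP.

\begin{definition}[Coin process]
A \emph{coin process} has a set $V$ of $n$ states and a terminal $\bot$, where all vectors take the value $0$. State $u$ has a reward $c_u$, a range $b_u\in\{0,\frac16\}$, and successors $u^+,u^-\in V\cup\{\bot\}$. Each state of $V$ has $O(1)$ predecessors. A policy is a vector $\xi$ with $|\xi_u|\le b_u$. Its matrix $P_\xi$ moves from $u$ to $u^\pm$ with probability $\frac12\pm\xi_u$. We require $(I-P_\xi)^{-1}\one\le\kappa\one$ for all policies. The Bellman operator at temperature $\tau\ge0$ is
\[F^\tau(x)_u=c_u+\max_{|\xi_u|\le b_u}\Big\{(P_\xi x)_u-\frac\tau2\xi_u^2\Big\}.\]
\end{definition}

In this section $\tau=1$. We write $F=F^1$ and let $x^*$ be its unique fixed point. Let $\xi(x)$ be the maximizing policy and $P(x)=P_{\xi(x)}$; these do not depend on the rewards. We have
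\begin{equation}\label{eq:convex}
F(x+z)\ge F(x)+P(x)z .
\end{equation}
Call $x$ a \emph{subsolution} if $x\le F(x)$. Then $x\le x^*$, and the regularized value of $\xi(x)$ is at least $x$. Subsolutions are closed under maxima and under subtracting nonnegative multiples of $\one$.

\subsection{Comparison with the linearization}

\begin{lemma}\label{lem:newton}
Let $x$ be a subsolution, and put $\rho=F(x)-x$, $g=x^*-x$, and $P=P(x)$.
\begin{enumerate}
\item $g\ge\rho+Pg$. In particular, $g\ge G\rho$ and $g(u^\pm)\le3g(u)$.
\item If $\|G\rho\|_\infty\le\frac1{18}$, then $\|g\|_\infty\le2\|G\rho\|_\infty$.
\item Suppose $g\le\eta\le\frac1{200}$ on a set $D$. For $u\in D$, let $\bar g_u$ be the expected value of $g$ at the first exit from $D$ of the $P$-walk from $u$. Then on $D$,
\[G^D\rho+\bar g\le g\le(1+30\eta)(G^D\rho+\bar g).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 and the lower bound in Item 3 follow from \eqref{eq:convex}. Fix $u$ and let $\xi_0=\xi(x)_u$. By strong concavity, the choice $\xi$ loses at least $\frac12(\xi-\xi_0)^2$ at $x$. Since all probabilities lie in $[\frac13,\frac23]$, the relative entropy between the two coins satisfies $\mathrm{KL}(\xi\|\xi_0)\le\frac92(\xi-\xi_0)^2$. Let $f=\exp(9g)-\one$. The Gibbs variational principle gives
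\[g_u-\rho_u=F(x+g)_u-F(x)_u\le\max_\xi\big\{(P_\xi g)_u-\tfrac19\mathrm{KL}(\xi\|\xi_0)\big\}\le\tfrac19\log\big(1+(Pf)_u\big).\]
Exponentiating and using $1-\exp(-t)\le t$, we obtain
\[f_u\le(Pf)_u+9\rho_u(1+f_u).\]
Hence $\|f\|_\infty\le9\|G\rho\|_\infty(1+\|f\|_\infty)$, and Item 2 follows from $9g\le f$. For Item 3, iterate the same inequality until the walk exits $D$. On $D$ and its successors $g\le3\eta$, so there $1+f\le\exp(27\eta)$ and $f\le9\exp(27\eta)g$. Finally, $\exp(27\eta)\le1+30\eta$.
\end{proof}

The next lemma lets us charge work done on an approximate chain to progress of the exact solution.

\begin{lemma}\label{lem:stable}
Let $x$ be a subsolution with $\|x^*-x\|_\infty\le1/(144k^2)$, where $k$ is a sufficiently large multiple of $\log N$. Let $G,h_C$ refer to $P(x)$, and let $G^*,h_C^*$ refer to $P(x^*)$. Up to negligible additive terms, $G\le6G^*$ and $h_C\le6h_C^*$.
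\end{lemma}
\begin{proof}
Let $g=x^*-x$ and $d=\xi(x)-\xi(x^*)$. Strong concavity at $x^*$ and $x\le F(x)$ give $g\ge P(x)g+\frac12d^2$, so $Gd^2\le2g$. Run the $P(x)$-walk from any state, and let $\Sigma$ be the sum of $d_u^2$ over its visits. From every start, $\E[36k^2\Sigma]\le\frac12$. The Markov property then gives $\E(36k^2\Sigma)^i\le i!\,2^{-i}$, so $\E\exp(36k^2\Sigma)\le2$. (This step is Khasminskii's lemma.)

Let $R$ be the likelihood ratio of the sequence of coin outcomes under $P(x)$ relative to $P(x^*)$. A step at $u$ adds to $\log R$ a term with mean at most $\frac92d_u^2$ and absolute value at most $3|d_u|$. By Hoeffding's lemma, $\E[R^j\exp(-9j^2\Sigma)]\le1$ for $j\ge1$. Cauchy--Schwarz with $j=2(k-1)$ gives $\E^*R^k=\E R^{k-1}\le2$. By H\"older's inequality, an event of probability $p$ under $P(x^*)$ has probability at most
\[2p^{1-1/k}\le6p+6\exp(-k)\]
under $P(x)$. Apply this to the event of hitting $C$, and to the event of being at $v$ at time $t$ for each $t\le2\kappa k$. Later times contribute at most $\kappa2^{-k}$ to $G$.
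\end{proof}

\subsection{The warm-start algorithm}

\begin{theorem}\label{thm:warm}
Let $x_0$ be a subsolution with $\|x^*-x_0\|_\infty\le7\kappa$, and let $1\le L\le\log N$ be an integer. We can compute a subsolution $x\ge x^*-\one$ in time
\[\kappa^{2/L}(\log N)^{O(L)}\big(n+\|x^*-x_0\|_1\big).\]
\end{theorem}

Let $\rho=F(x_0)-x_0$, which we may assume is nonzero. By Lemma~\ref{lem:newton}, $\rho\le7\kappa\one$. We choose $0=\lambda_0<\lambda_1<\cdots$, ending at $1$, and track the fixed points $x_s^*$ of
\[F_s=F-(1-\lambda_s)\rho .\]
These increase from $x_0^*=x_0$ to $x^*$. For a sufficiently small constant $c_0$, set
\[\theta=c_0/\log^3N,\qquad\beta=4\theta L,\qquad\eta=6\beta,\qquad q=\big\lceil(7\kappa^2/\beta+2)^{1/L}\big\rceil .\]
Then $60\eta^2\le\theta$, and Lemma~\ref{lem:stable} applies to errors at most $\beta$. The \emph{parent} $p(s)$ of $s\ge1$ is obtained by zeroing the lowest nonzero base-$q$ digit of $s$. The \emph{depth} of $s$ is its number of nonzero digits.

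The algorithm builds a locator for $P(x_0)$ by Proposition~\ref{prop:static}. We write $G_s,y_s,\tilde y_s,\cp_s$ for the quantities of $P(x_s)$. For $s=1,2,\ldots$, until $\lambda_s=1$, it does the following with $p=p(s)$.
\begin{enumerate}
\item Set $\lambda_s=\min\big\{1,\ \lambda_{s-1}+\beta/\min(7\kappa^2,\,2\tilde y_{s-1}^\top\rho)\big\}$. Let $\sigma=(\lambda_s-\lambda_p)\rho$, represented implicitly.
\item Let $C=\{x_{s-1}-x_p>2\beta\}$ and $w=\max(x_p,\,x_{s-1}-2\beta\one)$.
\item With the locator for $P(x_p)$, find $S_s\supseteq\{3\eta h_C\ge\theta\}\cup\{G_p\sigma\ge\theta\}$, where $h_C$ refers to $P(x_p)$. Note that $C\subseteq S_s$.
\item Let $\rho'=F_s(w)-w$, and let $G$ refer to $P(w)$. Find $z\ge0$ supported on $S_s$ with $(I-P(w))z\le\rho'$ and $z\ge G^{S_s}\rho'-\theta\one$. Set $x_s=w+z$.
\item Build a locator for $P(x_s)$ from the one for $P(x_p)$, by Proposition~\ref{prop:update}.
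\end{enumerate}
There are at most $7\kappa^2/\beta+1<q^L$ steps, so all depths are at most $L$.

\begin{proof}[Proof of Theorem~\ref{thm:warm}]
\emph{Implementation.} The first set in Step 3 comes from Lemma~\ref{lem:hull}. For the second, we keep the weights $\tilde y_p(u)\rho_u$ in a persistent tree with partial sums, which also serves Step 1. Draw $\lceil O(\log N)\tilde y_p^\top\sigma/\theta\rceil$ independent states in proportion to these weights, and let $r$ count them. Let $K$ be the kernel of $P(x_p)$. Then $(Kr)_u$ is a sum of independent variables in $[0,1]$, and its mean is a large multiple of $\log N$ whenever $(G_p\sigma)_u\ge\theta$. By a Chernoff bound, $\Locate(K,r)$ contains every such $u$. Together with \eqref{eq:size}, this gives
\begin{equation}\label{eq:Ss}
\cp_p(S_s)=\tO\big(1+\cp_p(C)+y_p^\top\sigma\big).
\end{equation}
In Step 4, solve $(I-P(w)_{S_sS_s})z'=\rho'-\zeta\one$ on $S_s$ with residual at most $\zeta=\theta/(2\kappa)$ in each coordinate. Since $\rho'\ge0$, as shown next, $z=\max(z',0)$ has the required properties.

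\emph{Correctness.} We show by induction that $x_s$ is a subsolution of $F_s$, and that
\[\epsilon_s:=\|x_s^*-x_s\|_\infty\le4\theta\cdot\mathrm{depth}(s)\le\beta .\]
Both $x_p$ and $x_{s-1}$ are subsolutions of $F_s$, so $w$ is one too. By \eqref{eq:convex}, so is $x_s$.

Step 1 ensures $(\lambda_s-\lambda_{s-1})\|G_{s-1}\rho\|_\infty\le\beta$, because $\|G_{s-1}\rho\|_\infty\le\min(7\kappa^2,y_{s-1}^\top\rho)$. With Item 1 of Lemma~\ref{lem:newton} for $F_{s-1}$, this gives $G_{s-1}(F_s(x_{s-1})-x_{s-1})\le2\beta\one$. Item 2 then gives $x_s^*-x_{s-1}\le4\beta\one$, so $x_s^*-w\le\eta\one$.

Outside $C$ we have $w=x_p$. Apply Item 3 to $F_s$ and $x_p$, with $D=V\setminus C$. The residual is $(F_p(x_p)-x_p)+\sigma$, and $G_p(F_p(x_p)-x_p)\le\epsilon_p\one$. The gap at the first state reached in $C$ is at most $3\eta$, by Item 1. So outside $S_s$,
\[x_s^*-w\le(1+30\eta)(\epsilon_p+G_p\sigma+3\eta h_C)\le\epsilon_p+2\theta+30\eta^2 .\]
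Now apply Item 3 to $w$, with $D=S_s$. It shows that on $S_s$, the quantity $x_s^*-w-G^{S_s}\rho'$ exceeds the last bound by at most $30\eta^2$. Hence $\epsilon_s\le\epsilon_p+3\theta+60\eta^2\le\epsilon_p+4\theta$.

\emph{Running time.} Let $\Delta_s=x_s^*-x_{p(s)}^*$ and $\Phi=\|x^*-x_0\|_1$. On $C$ we have $\Delta_s\ge x_{s-1}-x_p-\beta\ge\beta$. Item 1 of Lemma~\ref{lem:newton}, applied to $F_s$ and $x_p^*$, gives $\Delta_s\ge\sigma+P(x_p^*)\Delta_s$. So the chain $P(x_p^*)$ satisfies $G^*\sigma\le\Delta_s$ and $\beta h_C^*\le\Delta_s$. By Lemma~\ref{lem:stable} and \eqref{eq:Ss},
\[|S_s|\le\cp_p(S_s)=\tO(1+\|\Delta_s\|_1).\]
The vectors $x_s$ and $x_p$ agree outside $S_s$, so their chains differ only in the rows of predecessors of $S_s$. Each predecessor enters $S_s$ with probability at least $\frac13$, so the predecessors have capacity at most $3\cp_p(S_s)$. Every locator is obtained by at most $L$ updates. It therefore has $\Gamma=(\log N)^{O(L)}$ and $\delta\le(L+1)\delta_0\le0.1$.

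For Step 2, note that $p$ equals $s-1$ or is an ancestor of it. So $x_{s-1}-x_p$ is supported on the sets $S_t$ with $t>p$ on the tree path from $s-1$ to $p$. The corresponding $\Delta_t$ sum to at most $\Delta_s$, so we can afford to scan these sets. In total, step $s$ costs $(\log N)^{O(L)}(1+\|\Delta_s\|_1)$.

Each increment $x_t^*-x_{t-1}^*$ is part of at most $qL$ of the $\Delta_s$, so $\sum_s\|\Delta_s\|_1\le qL\Phi$. Every step but the last has $(\lambda_s-\lambda_{s-1})y_{s-1}^\top\rho\ge\beta/3$. By Lemmas~\ref{lem:newton} and~\ref{lem:stable} as above, such a step has $\|x_s^*-x_{s-1}^*\|_1=\Omega(\beta)$. Thus there are $O(1+\Phi/\beta)$ steps. Adding $\tO(n)$ for initialization and output proves the theorem.
\end{proof}

\section{Path following and general MDPs}\label{sec:path}

\subsection{Lowering the temperature}

\begin{proposition}\label{prop:path}
Given a coin process with rewards in $[-1,1]$ and an integer $1\le L\le\log N$, we can compute the fixed point of $F^0$ with negligible error in time $n\kappa^{1/2+2/L}(\log N)^{O(L)}$.
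\end{proposition}
\begin{proof}
The value of a policy $\xi$ at temperature $\tau$ is
\[\ell_\xi(\tau)=(I-P_\xi)^{-1}\big(c-\tfrac\tau2\xi^2\big),\]
which is affine in $\tau$. The fixed point of $F^\tau$ is $x(\tau)=\max_\xi\ell_\xi(\tau)$. Each coordinate of $x(\tau)$ is therefore convex, nonincreasing, and $\kappa$-Lipschitz. We maintain a policy with
\begin{equation}\label{eq:invariant}
\ell_\xi(\tau)\ge x(\tau)-\tau\one .
\end{equation}
The policy $\xi=0$ satisfies this at $\tau=2\kappa$.

A phase takes $\tau$ from $\tau_0$ to $\tau_0/2$ in $T=\lceil\sqrt\kappa\rceil$ steps of length $d=\tau_0/(2T)$. For the step from $\tau$ to $\tau-d$, define
\[\Psi(\tau)=x(\tau-d)-2x(\tau)+x(\tau+d)\ge0 .\]
By \eqref{eq:invariant},
\[\ell_\xi(\tau-d)=2\ell_\xi(\tau)-\ell_\xi(\tau+d)\ge x(\tau-d)-\Psi(\tau)-2\tau_0\one .\]
Compute $\ell_\xi(\tau-d)$ by Proposition~\ref{prop:solve}, first lowering the rewards by a negligible amount that exceeds the solver's residual. The result $x_0$ is a subsolution of $F^{\tau-d}$ with
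\[0\le x(\tau-d)-x_0\le\Psi(\tau)+3\tau_0\one .\]
The second differences telescope, so over a phase $\sum\Psi(\tau)\le d\kappa\one$.

Divide rewards and values by $\tau-d\ge\tau_0/2$ to make the temperature $1$. The initial gap is then at most $\kappa/T+6\le7\kappa$ in each coordinate, so Theorem~\ref{thm:warm} applies. The maximizing policy at its output satisfies \eqref{eq:invariant} at temperature $\tau-d$. Over a phase, the scaled $\ell_1$ gaps sum to at most
\[n(\kappa/T+6T)=O(n\sqrt\kappa).\]
This gives the stated time for one phase. After $O(\log N)$ phases, $\tau(\kappa+1)$ is negligible, and we output $\ell_\xi(\tau)$.
\end{proof}

\subsection{Reduction to coin processes}

\begin{lemma}\label{lem:reduce}
Given an MDP of size $m$ and horizon $H$, we can build in time $\tO(m)$ a coin process on $V\supseteq\cS$ with $n=\tO(m)$, $\kappa=\tO(H)$, and rewards in $[-1,1]$, whose optimal value on $\cS$ is within $\frac1{16H}$ of $v^*$.
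\end{lemma}
\begin{proof}
Let $k$ be an odd integer of order $\log(mH)$, with a large constant. Replace the choice at each state by a balanced binary tree of choices. Its leaves are the actions, and they carry the rewards. Replace each transition, including termination, by a balanced binary tree of random splits.

Implement a random split with $k$ fair coins, by comparing their outcomes with the first $k$ bits of its probability. Implement a binary choice with $k$ controlled coins followed by a majority vote. This takes $O(k^2)$ states, which record the number of flips and of heads. Biasing all coins one way selects the intended branch except with probability $\exp(-k/18)$. Finally, merge the arcs entering each state through a binary tree of states with $u^+=u^-$. There are $O(mk^2)$ states, and one step of the MDP takes $\tO(1)$ steps.

Each $p_a$ is perturbed by $O(2^{-k}\log(2m))\le\frac1{2H}$ in $\ell_1$ norm. Let $t\le H\one$ be the vector of maximum expected lifetimes in the MDP, so that $t_u\ge1+p_a^\top t$ for all $a\in\cA_u$. The perturbed transitions satisfy the same inequality with $\frac12$ in place of $1$. So every policy of the coin process simulates at most $2H$ steps in expectation. This gives $\kappa=\tO(H)$, and all values are $O(H)$ in magnitude.

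Each gadget therefore computes its maximum or its average up to error $O(H\exp(-k/18))$. The optimal value $\tilde v$ of the coin process, restricted to $\cS$, satisfies $\|\cT\tilde v-\tilde v\|_\infty=O(H\exp(-k/18)\log(2m))$. The claim follows from the standard bound $\|v-v^*\|_\infty\le H\|\cT v-v\|_\infty$, valid for every $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N=(mH)^{O(1)}$. We may assume $2L\le\log N$, since larger $L$ only weakens the bound. Lemma~\ref{lem:reduce} and Proposition~\ref{prop:path}, with $2L$ in place of $L$, give a routine that approximates $v^*$ within $\frac1{8H}$ in time $mH^{1/2+1/L}(\log N)^{O(L)}$. We stop any run that exceeds this time.

We apply iterative refinement, starting from $v=0$. Let $\zeta=\|\cT v-v\|_\infty$, so that $\|v-v^*\|_\infty\le H\zeta$. The MDP with rewards $r_a+p_a^\top v-v_u$, for $a\in\cA_u$, has optimal value $v^*-v$. All of these rewards are at most $\zeta$, and those of optimal actions are at least $-2H\zeta$. Delete the actions with smaller rewards, divide the rewards by $2H\zeta$, and call the routine. Adding the rescaled answer to $v$ gives a vector within $\zeta/4$ of $v^*$, whose residual is at most $\zeta/2$. We check the residual in time $O(m)$ and repeat the call if it has not halved.

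After $O(\log(H/\eps))$ successful calls, $\zeta\le\eps/(2H)$. Then $v$ is within $\eps/2$ of both $v^*$ and the value of its greedy policy, so that policy is $\eps$-optimal.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:square}}\label{app:square}

The argument follows \cite{CKPPRSV17}. Let $Q=I-tA\ge0$ and $\hat A=A(I-\frac t2A)=\frac1{2t}(I-Q^2)$. The row and column sums of $\hat A$ are at least $\alpha-t\alpha^2/2\ge\alpha':=\alpha-t/2\ge\frac14$. Write $Q^2=\sum_ws_wa_wb_w^\top$, where $a_w$ and $b_w$ are column $w$ and row $w$ of $Q$, normalized to probability vectors.

Fix $w$, drop the subscript, and restrict to the supports of $a$ and $b$. Let $k=O(\epsilon^{-2}\log N)$. For each $i$ draw $k$ indices $j\sim b$, and for each $j$ draw $k$ indices $i\sim a$. Each drawn pair adds $\frac{a_ib_j}{k(a_i+b_j)}$ to $X_{ij}$, so $\E X=ab^\top$. Multiply on the left by $\diag(a)^{-1/2}$ and on the right by $\diag(b)^{-1/2}$. Each summand then has norm at most $\frac1{2k}$, and both matrix variances are at most $\frac1k$. By the matrix Bernstein inequality \cite{Tro12}, the normalized error has norm at most $\epsilon$. By Chernoff bounds, the row and column sums of $X$ are within a factor $1\pm\epsilon$ of $a$ and $b$.

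Divide $X$ by $1+\epsilon$, and greedily add a nonnegative matrix with at most $\nnz(a)+\nnz(b)$ entries to restore the sums $a$ and $b$ exactly. The added matrix has sums at most $2\epsilon a$ and $2\epsilon b$, so its normalized norm is at most $2\epsilon$. The error now annihilates constants on both sides, so
\[|x^\top(X-ab^\top)z|\le O(\epsilon)\sqrt{\mathrm{Var}_a(x)\,\mathrm{Var}_b(z)} .\]
On the other hand,
\[x^\top(I-Q^2)x\ge\frac12\sum_{i,j}(Q^2)_{ij}(x_i-x_j)^2\ge\frac12\sum_ws_w\big(\mathrm{Var}_{a_w}(x)+\mathrm{Var}_{b_w}(x)\big).\]
By Cauchy--Schwarz, $B=\frac1{2t}(I-\sum_ws_wX_w)\approx_{O(\epsilon)}\hat A$. The matrix $B$ has the same row and column sums as $\hat A$, and $\tO(\nnz(A)\epsilon^{-2})$ nonzeros.

Round every entry of $B-\alpha'I$ up to a multiple of a negligible $\zeta$. This keeps the off-diagonal entries nonpositive and the sums nonnegative. The error is harmless because $x^\top\hat Ax\ge\frac14\|x\|_2^2$. Add one row and one column to make all sums zero, and apply Proposition~\ref{prop:sparsify} in units of $\zeta$. Delete the extra row and column and add back $\alpha'I$. The result is balanced, has sums at least $\alpha'$, and $O(\epsilon)$-approximates $\hat A$. Rescaling $\epsilon$ by a constant completes the proof. \qed

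\end{document}
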